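# Every three-dimensional convex body has an inscribed regular octahedron

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the boundary of every convex body in $\mathbb R^3$ contains the six vertices of a regular octahedron. This settles the octahedron problem listed by Klee and Wagon. The answer was known for smooth bodies and for simple polytopes, but not for all polytopes. The same conclusion holds for all triangular antiprisms taller than the regular octahedron, and for surfaces that are $C^0$-close to a convex surface. The proof blows up collapsing octahedra and shows that the resulting infinitesimal octahedra cannot carry the topological obstruction.

## 1. Introduction

A *convex body* is a compact convex set with nonempty interior. A polytope is *inscribed* in a set if all its vertices lie on the boundary of that set.

Does every convex body in $\mathbb R^3$ have an inscribed regular octahedron? This is the spatial analogue of the square peg problem for convex curves. Pucci [P] published an argument in 1956, but it is flawed (see [HLM, KW]). Klee and Wagon list the question as open [KW, Problem 11.5].

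### Previous results

The answer was known to be positive for the following classes.

- Centrally symmetric bodies, by Kakutani's theorem [Kak] applied to the radial function.
- Smooth bodies, by Makeev [Mak].
- *Non-angular* bodies, by Karasev [K1]. For these bodies, any three orthogonal lines through a boundary point include one that meets the interior. Karasev also treats all prime power dimensions [K1, K2], and he leaves open whether non-angularity can be dropped.
- Simple polytopes, by Akopyan and Karasev [AK]. They also allow non-simple vertices whose solid angles do not fit into a regular spherical triangle of side $\pi/3$.

The general case does not follow by approximation. Octahedra inscribed in smooth approximations of a body may shrink into a sharp vertex.

### New results

**Theorem A.** *Every convex body in $\mathbb R^3$ has an inscribed regular octahedron.*

We prove a stronger statement. Fix $\gamma\in[0,1)$ and unit vectors $v_0,v_1,v_2$, indexed modulo 3, with $\langle v_i,v_j\rangle=\gamma$ for $i\ne j$. They form a basis. A *$\gamma$-octahedron of size $r>0$* is a polytope with vertices
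$$c\pm r\rho v_i\quad(i=0,1,2),\qquad c\in\mathbb R^3,\ \rho\in SO(3).$$
For $\gamma=0$ this is a regular octahedron. As $\gamma$ varies, we obtain all right antiprisms over an equilateral triangle whose lateral edges are at least as long as their base edges. Let $B$ be the closed unit ball.

**Theorem B.** *For every $\gamma\in[0,1)$ and $\Lambda\ge1$ there is $\varepsilon>0$ with the following property. Let $K$ be a convex body with $B\subset K\subset\Lambda B$, and let $U$ be any set with*
$$(1-\varepsilon)K\subset U\subset(1+\varepsilon)K .$$
*Then uncountably many $\gamma$-octahedra of size at least $\varepsilon$ are inscribed in $U$.*

After a similarity, Theorem A is the case $\gamma=0$, $U=K$. No convexity or regularity is required of $U$. The case $\gamma>0$ is new even for simple polytopes: Akopyan and Karasev remark that non-regular antiprisms seem out of reach of their method. Theorem B is similar in form to Matschke's theorem on squares inscribed in curves lying in an annulus [Mat]. We make no claim about flatter antiprisms or about higher dimensions.

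### Method

We use the idea that Vrećica and Živaljević [VZ] introduced for polygons inscribed in smooth curves. They rescale collapsing configurations and keep the limits as a new boundary of the configuration space. In their setting this boundary contains no solutions, so the obstruction survives a deformation to a model curve.

We deform $K$ to a ball and blow up collapsing octahedra in the same way. The limits are octahedra inscribed in tangent cones (Section 3). The difficulty is that such boundary solutions do exist [AK].

The main new ingredient is Proposition 3: two octahedra inscribed in one convex cone, and facing the same way, never differ by a half-turn. On the other hand, any loop carrying the obstruction contains two octahedra of equal size that do differ by a half-turn (Section 4). So such a loop cannot collapse (Section 5).

The $\mathbb Z/3$ obstruction is that of Makeev and Karasev, and we include a proof of the form we need. The ideas of localizing it at vertices and of opening up solid angles come from [AK].

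## 2. Octahedra inscribed in a cone

All cones have apex $0$. A cone is *pointed* if it contains no line. The recession cone of a closed convex set $L$ is $\operatorname{rec}L=\{w:L+w\subset L\}$. The first lemma is a version of an observation in [AK].

**Lemma 1.** *Let $L\subset\mathbb R^3$ be closed and convex, and suppose that $\operatorname{rec}L$ has nonempty interior. Let $e_0,e_1,e_2$ be a basis with $c\pm e_i\in\partial L$ for all $i$. Then every $w=\sum w_ie_i\in\operatorname{int}\operatorname{rec}L$ satisfies*
$$|w_m|<|w_i|+|w_j|\qquad(\{i,j,m\}=\{0,1,2\}).\tag{1}$$
*In particular, the coordinates $w_i$ are nonzero and their signs $\epsilon_i$ do not depend on $w$. The cone $\operatorname{rec}L$ lies in the pointed cone spanned by the three vectors $\epsilon_ie_i+\epsilon_je_j$, $i\ne j$.*

*Proof.* We have $L+w\subset\operatorname{int}L$, so $w\neq0$. Suppose that $|w_0|\ge|w_1|+|w_2|$, and scale $w$ so that $|w_0|=1$. The point $c-w_1e_1-w_2e_2$ lies in the convex hull of the six vertices, hence in $L$. Adding $w$ shows that the vertex $c+w_0e_0$ is interior to $L$, a contradiction. This proves (1).

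The inequalities (1) force $w_i\ne0$, and the signs are constant by connectedness. Finally,
$$w=\sum_{i<j}\tfrac12\bigl(|w_i|+|w_j|-|w_m|\bigr)(\epsilon_ie_i+\epsilon_je_j).\qquad\square$$

We also need a planar fact. We say that an angle $\theta$ *represents* a line if the line is parallel to $(\cos\theta,\sin\theta)$.

**Lemma 2.** *Let $D\subset\mathbb R^2$ be closed and convex, with nonempty interior and containing no line. Orient $\partial D$ counterclockwise, and let $a_k\ne b_k$ be points of $\partial D$.*

*(a) Suppose that $D$ is bounded and that each of $(a_0,\dots,a_5)$ and $(b_0,\dots,b_5)$ is in positive cyclic order. Then the lines $a_kb_k$ are represented by angles $\theta_0\le\dots\le\theta_5\le\theta_6:=\theta_0+2\pi$.*

*(b) Suppose that $D$ is unbounded and that each of $(a_1,\dots,a_4)$ and $(b_1,\dots,b_4)$ is increasing along $\partial D\cong\mathbb R$. Then the lines $a_kb_k$ are represented by angles $\theta_1\le\dots\le\theta_4\le\theta_1+\pi$.*

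*Proof.* Parametrize $\partial D$ by $\varphi:\mathbb R\to\partial D$, with period 1 in case (a). Let $\Theta(s,t)$ be a continuous argument of $\varphi(t)-\varphi(s)$. It is defined for $s<t<s+1$ in case (a), and for $s<t$ in case (b). By convexity, $\Theta$ is nondecreasing in each variable. Write $a_k=\varphi(s_k)$ and $b_k=\varphi(t_k)$ with $(s_k)$ and $(t_k)$ increasing.

(b) Rotate so that $(0,1)\in\operatorname{rec}D$. The first coordinate of $\varphi$ is then nondecreasing, so we may take $\Theta\in[-\pi/2,\pi/2]$. Put $\theta_k=\Theta(\min(s_k,t_k),\max(s_k,t_k))$.

(a) Choose the parameters so that $s_5<s_6:=s_0+1$ and $t_5<t_6:=t_0+1$. With $j$ ranging over $\mathbb Z$, define
$$F(s,t)=\begin{cases}(s+j,\ t-j)&\text{if }2j\le t-s\le2j+1,\\ (t-j,\ s+j)&\text{if }2j-1\le t-s\le2j.\end{cases}$$
The formulas agree on overlaps. Both components of $F$ are nondecreasing in $s$ and $t$, and $F(s+1,t+1)=F(s,t)+(1,1)$. Since $t_k-s_k\notin\mathbb Z$, the point $F(s_k,t_k)$ lies in the domain of $\Theta$. It describes the same unordered pair $\{a_k,b_k\}$. Put $\theta_k=\Theta(F(s_k,t_k))$. $\square$

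A *half-turn* is a rotation through the angle $\pi$.

**Proposition 3.** *Let $C\subset\mathbb R^3$ be a closed convex cone with nonempty interior. Let $e_0,e_1,e_2$ be a basis with $\langle e_i,e_j\rangle\ge0$ for all $i,j$. Let $H$ be a half-turn, and put $e_i'=He_i$. Suppose that all twelve points*
$$c\pm e_i,\qquad c'\pm e_i'$$
*lie on $\partial C$. Then no $w\in\operatorname{int}C$ has positive coordinates in both bases $(e_i)$ and $(e'_i)$.*

*Proof.* Suppose that such a $w$ exists. By Lemma 1, $C$ is pointed. Also, every point of $\operatorname{int}C$ has positive coordinates satisfying (1) in both bases. This applies to the centres $c=\sum c_ie_i$ and $c'=\sum c_i'e_i'$.

For $k\in\mathbb Z/6$, reading the indices of $e$ and $e'$ modulo 3, put
$$p_k=c+(-1)^ke_k,\qquad p_k'=c'-(-1)^ke_k',\qquad q_k=p_k'-p_k .$$

**Step 1: the two sequences have the same cyclic order.**
The rays of $\partial C$ form a circle $\Gamma$. For $z\in\operatorname{int}C$, projection along $z$ maps $\partial C$ homeomorphically onto the plane $\mathbb R^3/\mathbb Rz$. Orient this plane by $\det(z,\cdot,\cdot)$. By continuity, the induced orientation of $\Gamma$ does not depend on $z$.

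Take $z=c$. The images $\bar e_i$ satisfy $\sum c_i\bar e_i=0$ with all $c_i>0$. Hence
$$\bar e_0,\ -\bar e_1,\ \bar e_2,\ -\bar e_0,\ \bar e_1,\ -\bar e_2$$
span six distinct rays in cyclic order. So do $p_0,\dots,p_5$, and likewise $p_0',\dots,p_5'$. The two orientations agree, because $\det H=1$ and
$$\det(c,p_0,p_1)=-c_2\det(e_0,e_1,e_2),\qquad \det(c',p_0',p_1')=-c_2'\det(e_0',e_1',e_2').$$

**Step 2: a formula for $q_k$.**
Both $w$ and $Hw$ have positive coordinates in the basis $(e_i)$. So does the unit vector $u=(w+Hw)/|w+Hw|$, which spans the axis of $H$. Since $Hu=u$, it has the same coordinates $u_i>0$ in both bases. As $\langle e_i,e_j\rangle\ge0$, we get
$$e_i+e_i'=\lambda_iu,\qquad\lambda_i=2\langle u,e_i\rangle>0 .$$
With $d=c'-c$, this gives
$$q_k=d-(-1)^k\lambda_ku .\tag{2}$$

**Step 3: $d$ and $u$ are linearly independent.**
Suppose that $d=\alpha u$. Exchanging the two octahedra if necessary, assume $\alpha\ge0$.

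Choose linear functionals $N_i$, nonnegative on $C$, with $N_i(c'+e_i')=0$ and $N_i(c')=1$. Then $N_i(e_i')=-1$. Also $N_i(e_j')\le1$, because $c'-e_j'\in C$. Applying $N_i$ to
$$(c'+e_i')-(c-e_i)=(\alpha+\lambda_i)u$$
gives $N_i(u)\le0$.

Choose $m$ to maximize $\beta=u_m/c_m'>0$. Let $i,j$ be the other two indices, and put $N=N_i+N_j$. The vector $\beta c'-u$ is a nonnegative combination of $e_i'$ and $e_j'$, and $N$ is nonpositive on both. Therefore
$$0\ge N(\beta c'-u)=2\beta-N(u)>0,$$
a contradiction.

**Step 4: the directions of the $q_k$ cannot alternate.**
Let $\Pi=\operatorname{span}(d,u)$. The lines $\mathbb Rd$ and $\mathbb Ru$ divide the projective line of directions in $\Pi$ into two open arcs. Formula (2) shows:

> $(\ast)$ The direction of $q_k$ lies in one of these arcs for even $k$, and in the other for odd $k$.

Let $\ell$ be a linear functional with kernel $\Pi$, and put $y_k=\ell(p_k)=\ell(p_k')$. After possibly changing the sign of $\ell$, one of the three cases below holds.

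In the first two cases we use the planar convex set $D=C\cap\{\ell=1\}$, whose boundary is identified with $\Gamma\cap\{\ell>0\}$. When $y_k>0$, the points $a_k=p_k/y_k$ and $b_k=p_k'/y_k$ lie on $\partial D$, and $b_k-a_k=q_k/y_k\neq0$. Call an angle *special* if it represents $\mathbb Rd$ or $\mathbb Ru$.

*Case 1: all $y_k>0$.* If $D$ is unbounded, intersect it with a large disc. This preserves the cyclic orders of the $a_k$ and of the $b_k$. Apply Lemma 2(a), using Step 1. By $(\ast)$, each of the six intervals $(\theta_k,\theta_{k+1})$ contains a special angle. But $(\theta_0,\theta_0+2\pi)$ contains at most four special angles.

*Case 2: all $y_k\ge0$, and some $y_k=0$.* Now $\ell$ is nonnegative on both octahedra, so $\ell(c)=\ell(c')>0$. Hence $y_k$ and $y_{k+3}$ cannot both vanish.

Suppose that $y_k=y_{k+2}=0$. If $k$ is even, then $\ell(c+e_i)=\ell(c+e_j)=0$ for some $i\ne j$. For the third index $m$ we have $\ell(e_m)\le\ell(c)$. By (1),
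$$\ell(c)=c_i\ell(e_i)+c_j\ell(e_j)+c_m\ell(e_m)\le(c_m-c_i-c_j)\,\ell(c)<0,$$
which is impossible. If $k$ is odd, the same argument applies to the second octahedron.

Thus $y_k$ vanishes at just one index, or at just two adjacent indices. So there is $j$ with $y_j=0$ and $y_{j+1},\dots,y_{j+4}>0$. The set $D$ is unbounded in the direction $p_j$. The arc $\Gamma\cap\{\ell>0\}$ misses the rays of $p_j$ and $p_j'$. By Step 1, both $a_{j+1},\dots,a_{j+4}$ and $b_{j+1},\dots,b_{j+4}$ therefore occur in order along $\partial D$, in the same direction.

Lemma 2(b) and $(\ast)$ now give three special angles in an open interval of length at most $\pi$. But such an interval contains at most two.

*Case 3: the $y_k$ take both signs.* Then $\Pi$ meets $\operatorname{int}C$. Choose linear coordinates $(x,y,z)$ with $y=\ell$ and $(0,0,1)\in\operatorname{int}C$. In these coordinates $C=\{z\ge h(x,y)\}$, where $h:\mathbb R^2\to\mathbb R$ is convex and positively homogeneous.

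Let $(x_k,y_k)$ and $(x_k',y_k)$ be the projections of $p_k$ and $p_k'$. By Step 1, after possibly replacing $x$ by $-x$, both sequences go once clockwise around the origin. Since $q_k\ne0$, we have $x_k\ne x_k'$. So $q_k$ has the finite slope
$$\mu_k=\frac{h(x_k',y_k)-h(x_k,y_k)}{x_k'-x_k}.$$
Subadditivity of $h$ gives $-h(-1,0)\le\mu_k\le h(1,0)$.

The indices with $y_k>0$ form a block of consecutive indices, and so do those with $y_k<0$. Going once around, we see the following.

- Along the positive block, $x_k/y_k$ and $x_k'/y_k$ increase. The number $\mu_k$ is the slope of the secant of the convex function $h(\cdot,1)$ between these two arguments. So $\mu_k$ is nondecreasing.
- If an index with $y_k=0$ follows this block, then $x_k,x_k'>0$. So $\mu_k=h(1,0)$, the largest possible value.
- Along the negative block, $x_k/|y_k|$ and $x_k'/|y_k|$ decrease. Using $h(\cdot,-1)$, we see that $\mu_k$ is nonincreasing.
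- If an index with $y_k=0$ follows this block, then $x_k,x_k'<0$. So $\mu_k=-h(-1,0)$, the smallest possible value.

The cyclic sequence $(\mu_k)$ thus consists of a nondecreasing run followed by a nonincreasing run. It crosses any threshold at most twice. Hence its membership in any interval of $\mathbb R$ changes at most four times around the cycle.

One of the two arcs in $(\ast)$ omits the vertical direction, so it corresponds to an interval of slopes. By $(\ast)$, membership in this interval changes six times. This contradiction finishes the proof. $\square$

## 3. Blowing up collapsing octahedra

Fix $\gamma$ and a convex body $K$ with $B\subset K\subset\Lambda B$. We deform $K$ to a ball by
$$K_t=\operatorname{conv}(K\cup tB),\qquad1\le t\le\Lambda .$$
Thus $K_1=K$ and $K_\Lambda=\Lambda B$. This deformation opens the vertices of $K$ without rounding them. For $t\le t'$ we have $K_t\subset K_{t'}\subset(t'/t)K_t$, so $K_t$ and $\partial K_t$ depend continuously on $t$.

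For $p\in K_t$, the *tangent cone* $T(K_t,p)$ is the closure of $\mathbb R_{\ge0}(K_t-p)$. Its polar is the *normal cone* at $p$. If $\nu$ is interior to the normal cone, then
$$\langle\nu,x-p\rangle<0\quad\text{for all }x\in K_t\setminus\{p\}.\tag{3}$$

Call a sequence $(c_n,r_n,\rho_n,t_n)$ *collapsing* if $r_n\to0$ and
$$\operatorname{dist}(c_n\pm r_n\rho_nv_i,\ \partial K_{t_n})=o(r_n)$$
for all six vertices.

**Proposition 4.** *There is a finite set $S\subset\partial K$ with the following property. Every collapsing sequence has a subsequence along which*
$$t_n\to t,\qquad\rho_n\to\rho,\qquad\frac{c_n-p}{r_n}\to c$$
*for some $p\in S$, and the six points $c\pm\rho v_i$ lie on the boundary of $T(K_t,p)$.*

*Proof.* For each of the eight choices of signs $\epsilon_i$, consider the cone spanned by the vectors $\epsilon_iv_i+\epsilon_jv_j$, $i\neq j$. Call a cone *sharp* if it lies in a rotated copy of one of these eight cones. Let $S$ be the set of $p\in K$ for which $T(K,p)$ is sharp.

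The normal cones of $K$ at the points of $S$ have solid angles bounded below by a positive constant. By (3), their interiors are disjoint. Hence $S$ is finite.

*Passing to a limit.* Given a collapsing sequence, pass to a subsequence with $t_n\to t$, $\rho_n\to\rho$ and $c_n\to p\in\partial K_t$. The sets
$$L_n=(K_{t_n}-c_n)/r_n$$
all meet a fixed ball. So we may assume that they converge to a nonempty closed convex set $L$ in the sense of Kuratowski. This means that every point of $L$ is a limit of points $x_n\in L_n$, and every cluster point of a sequence $x_n\in L_n$ lies in $L$.

A limit of boundary points of the $L_n$ is a boundary point of $L$, as one sees by taking a limit of unit outer normals. Hence $\pm\rho v_i\in\partial L$. We also have
$$x_n\in L_n,\quad\lambda_n\to0^+,\quad\lambda_nx_n\to z\quad\Longrightarrow\quad z\in\operatorname{rec}L.\tag{4}$$
Indeed, if $y_n\in L_n$ tends to $y\in L$, then $(1-\lambda_n)y_n+\lambda_nx_n\in L_n$ tends to $y+z$.

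*The point $p$ lies in $S$.* Put $C=T(K_t,p)$. Taking $\lambda_n=r_n$ in (4) gives $K_t-p\subset\operatorname{rec}L$, so $C\subset\operatorname{rec}L$. By Lemma 1, both $\operatorname{rec}L$ and $C$ are sharp.

In particular, $p$ lies in no ball of positive radius contained in $K_t$. Every point of $K_t\setminus K$ does lie in such a ball, of the form $(1-\lambda)x+\lambda tB$ with $x\in K$ and $0<\lambda\le1$. Hence $p\in K$ and $p\notin tB$. Since $T(K,p)\subset C$, we get $p\in S$.

*Rescalings about $p$ stay in $C$.* We claim that
$$x_n\in K_{t_n},\quad\lambda_n>0,\quad\lambda_n(x_n-p)\to z\quad\Longrightarrow\quad z\in C.\tag{5}$$
Let $\nu$ be interior to the polar cone of $C$. Since $p\notin tB$, inequality (3) gives $t|\nu|<\langle\nu,p\rangle$. Thus $t_n|\nu|<\langle\nu,p\rangle$ for large $n$. So the inequality $\langle\nu,x-p\rangle\le0$ holds on $t_nB$ as well as on $K$, and hence on $K_{t_n}$. It follows that $\langle\nu,z\rangle\le0$. Since $C$ is pointed, such $\nu$ are dense in its polar cone. This proves (5).

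*The sequence $(c_n-p)/r_n$ is bounded.* Otherwise, along a subsequence, $|c_n-p|/r_n\to\infty$ and $(c_n-p)/|c_n-p|$ tends to a unit vector $z$. Since $c_n$ is within $O(r_n)$ of $K_{t_n}$, statement (5) gives $z\in C\subset\operatorname{rec}L$. Since $p\in K\subset K_{t_n}$, we have $(p-c_n)/r_n\in L_n$, and (4) gives $-z\in\operatorname{rec}L$. This is impossible, because $\operatorname{rec}L$ is pointed.

We may therefore assume that $(c_n-p)/r_n\to c$. Then $L+c$ is the limit of the sets $(K_{t_n}-p)/r_n$. It lies in $C$ by (5). It contains $0$, so it contains $\operatorname{rec}L\supset C$. Hence $L+c=C$, and $c\pm\rho v_i\in\partial C$. $\square$

## 4. Twisted loops

Let $\sigma\in SO(3)$ be the rotation with $\sigma v_i=v_{i+1}$. It generates a free action of $\mathbb Z/3$ on triples $(c,r,\rho)$, by $(c,r,\rho)\sigma=(c,r,\rho\sigma)$. A *twisted loop* is a continuous path
$$\omega(s)=(c(s),r(s),\rho(s)),\quad s\in\mathbb R,\qquad\text{with}\quad\omega(s+1)=\omega(s)\sigma .$$
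Along a twisted loop, the octahedron returns to its position with its three axes cyclically permuted.

**Lemma 5.** *On every twisted loop there are parameters $s,s'$ such that $r(s)=r(s')$ and $\rho(s')\rho(s)^{-1}$ is a half-turn.*

*Proof.* Lift $\rho(s)$ to a path $\zeta(s)$ of unit quaternions. Then $\zeta(s+1)=\zeta(s)\kappa$ for a fixed lift $\kappa$ of $\sigma$. We have $\operatorname{Re}\kappa=\pm\frac12$ and $\operatorname{Re}(\kappa^2)=-\frac12$.

Choose $s_0<s_1$ so that the periodic function $r$ is minimal at $s_0$ and maximal at $s_1$. On the rectangle $[s_0,s_1]\times[0,2]$, put
$$F(s,h)=r(s+h)-r(s),\qquad G(s,h)=\operatorname{Re}\bigl(\zeta(s+h)\zeta(s)^{-1}\bigr).$$
Then
$$F(s_0,h)\ge0\ge F(s_1,h),\qquad G(s,0)=1,\qquad G(s,2)=-\tfrac12 .$$
By the Poincaré–Miranda theorem, $F$ and $G$ have a common zero $(s,h)$. A unit quaternion with real part zero represents a half-turn, so we may take $s'=s+h$. $\square$

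The next statement is a form of the obstruction used in [Mak, K1, AK]. We allow the surface to depend on the size of the octahedron.

**Proposition 6.** *Let $0<\delta<\Lambda$, and let $f:\mathbb R^3\times[\delta,2\Lambda]\to\mathbb R$ be continuous. Assume that $f(x,\delta)$ has the same sign as $|x|-\Lambda$, and that $f(x,r)>0$ whenever $|x|\ge2\Lambda$. Define*
$$Y=2\Lambda B\times[\delta,2\Lambda]\times SO(3),\qquad\Phi(c,r,\rho)=\bigl(f(c\pm r\rho v_i,\,r)\bigr)_{i,\pm}\in\mathbb R^6 .$$
*Then every open neighbourhood of $\Phi^{-1}(0)$ in $Y$ contains a twisted loop.*

*Proof.* Let $\mathbb Z/3$ act on $\mathbb R^6$ by shifting the index $i$. Equivariant maps $Y\to\mathbb R^6$, such as $\Phi$, are sections of a rank 6 vector bundle over the compact 7-manifold $Y/(\mathbb Z/3)$. The group has odd order, so both the manifold and the bundle are orientable. Fix orientations.

Call a section *admissible* if it has no zeros on the boundary. The zero set of a smooth transverse admissible section is a closed oriented 1-manifold. Let $M\in\mathbb Z/3$ be the sum, over its components, of the monodromies of the covering $Y\to Y/(\mathbb Z/3)$. A generic admissible homotopy gives an oriented cobordism of zero sets. So $M$ depends only on the admissible homotopy class. We show that $M\ne0$ for the class of $\Phi$.

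*Reduction to a model.* First deform $f$ linearly to $|x|^2-\Lambda^2$. This homotopy is admissible. If $|c|=2\Lambda$ or $r=2\Lambda$, then some vertex has norm at least $2\Lambda$, so the corresponding component is positive. A zero with $r=\delta$ would be an octahedron inscribed in $\Lambda B$, but all such octahedra have $c=0$ and $r=\Lambda$.

Let $\bar v=(v_0+v_1+v_2)/3$. Choose the unit vector $a$ parallel to $\bar v$ so that $\sigma=R_{2\pi/3}$, where $R_\theta$ is the rotation about $a$ through the angle $\theta$. Put
$$g_i(\rho)=\langle\rho^{-1}a,\ v_i-\bar v\rangle,\qquad\text{so that}\quad g_0+g_1+g_2=0 .$$
Continue with the equivariant homotopy whose components are
$$|c|^2+r^2-\Lambda^2\pm2r\langle c,\rho v_i\rangle+\lambda g_i(\rho),\qquad0\le\lambda\le1 .$$
At a zero, taking differences gives $c=0$, and then summing gives $r=\Lambda$. So this homotopy is also admissible.

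*The model.* At $\lambda=1$, a linear change of coordinates in $\mathbb R^6$ turns the map into
$$\bigl((r\langle c,\rho v_i\rangle)_i,\ \ |c|^2+r^2-\Lambda^2,\ \ P(\rho^{-1}a)\bigr)\in\mathbb R^3\times\mathbb R\times a^\perp,$$
where $P$ is the orthogonal projection onto $a^\perp$. At a zero, the derivative is block diagonal. The first two blocks are invertible, and their determinants do not depend on $\rho$.

The map $\rho\mapsto\rho^{-1}a$ is a circle bundle $SO(3)\to S^2$. Orient all its fibres by $\theta\mapsto R_\theta\rho$. The map $P:S^2\to a^\perp$ has two nondegenerate zeros $\pm a$, and they have opposite signs. Thus the model is transverse. Up to one overall sign, its zero set is the fibre over $a$ minus the fibre over $-a$.

On the fibre over $\pm a$ we have $R_\theta\rho=\rho R_{\pm\theta}$. So the image of this fibre in the quotient has monodromy $\pm1$. Therefore
$$M=\pm\bigl(1-(-1)\bigr)=\pm2\ne0\quad\text{in }\mathbb Z/3 .$$

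*Conclusion.* Let $W$ be an open neighbourhood of $\Phi^{-1}(0)$. By compactness, a sufficiently close smooth transverse approximation of the section $\Phi$ has all its zeros in $W$. It is also admissibly homotopic to $\Phi$. Hence some component of its zero set has nonzero monodromy. Traversed in the appropriate direction, this component lifts to a twisted loop in $W$. $\square$

## 5. Proof of Theorem B

Suppose that the theorem fails for some $\gamma$ and $\Lambda$. Take counterexamples with $\varepsilon=\varepsilon_n\to0$, and apply the Blaschke selection theorem to their convex bodies. We obtain a convex body $K$ with $B\subset K\subset\Lambda B$, positive numbers $\eta_n\to0$, and sets $U_n$ with
$$(1-\eta_n)K\subset U_n\subset(1+\eta_n)K .$$
Only countably many $\gamma$-octahedra of size at least $\varepsilon_n$ are inscribed in $U_n$.

Let $K_t$ and $S$ be as in Section 3. Put
$$\delta_n=\sqrt{\eta_n},\qquad\beta_n=\max(\varepsilon_n,3\delta_n).$$
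Both sequences tend to $0$. We consider only large $n$.

**Step 1: the test map.**
For a nonempty bounded set $A$, put
$$f_A(x)=\operatorname{dist}(x,A)-\operatorname{dist}(x,\mathbb R^3\setminus A).$$
This function is continuous, and its zero set is $\partial A$. Choose continuous functions $\tau_n:(0,\infty)\to[1,\Lambda]$ and $\chi_n:(0,\infty)\to[0,1]$ such that

- $\tau_n(r)=\Lambda$ for $r\le\delta_n$, and $\tau_n(r)=1$ for $r\ge2\delta_n$;
- $\chi_n(r)=0$ for $r\le2\delta_n$, and $\chi_n(r)=1$ for $r\ge3\delta_n$.

The function
$$f_n(x,r)=(1-\chi_n(r))\,f_{K_{\tau_n(r)}}(x)+\chi_n(r)\,f_{U_n}(x)$$
satisfies the hypotheses of Proposition 6 with $\delta=\delta_n$. Let $Z_n$ be the zero set of the associated map $\Phi$. It has two properties.

(i) *For $(c,r,\rho)\in Z_n$, all six vertices are within $\Lambda\eta_n$ of $\partial K_{\tau_n(r)}$.*

For $r\le2\delta_n$, the vertices lie on this surface. For $r\ge2\delta_n$, we have $K_{\tau_n(r)}=K$. Both $f_K$ and $f_{U_n}$ are negative in the interior of $(1-\eta_n)K$ and positive outside $(1+\eta_n)K$. So the vertices lie in the closed shell between these two bodies.

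(ii) *The set $Z_n\cap\{r\ge\beta_n\}$ is countable.*

Its points describe octahedra of size at least $\varepsilon_n$ inscribed in $U_n$. Each octahedron is described by only finitely many triples.

**Step 2: the twisted loops collapse.**
Fix $n$, and use the operator norm metric on $SO(3)$. For each $j$, Proposition 6 gives a twisted loop in the $1/j$-neighbourhood of $Z_n$. We claim that $r<2\beta_n$ on the whole loop when $j$ is large.

Suppose that this fails for infinitely many $j$. For each such $j$, start at a parameter $s$ with $r(s)\ge2\beta_n$. Follow the loop until either $r=\beta_n$ or the parameter reaches $s+1$. This gives a compact connected subset of $\{r\ge\beta_n\}$ of diameter at least $\min(\beta_n,\|\sigma-I\|)$.

A subsequence of these sets converges in the Hausdorff metric. The limit is a connected subset of $Z_n\cap\{r\ge\beta_n\}$ with more than one point. It is therefore uncountable, contrary to (ii). This proves the claim.

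Taking $j$ large, and using (i) and uniform continuity, we obtain a twisted loop $\omega_n(s)=(c_n(s),r_n(s),\rho_n(s))$ such that, for all $s$ and all six vertices,
$$\delta_n\le r_n(s)<2\beta_n,\qquad\operatorname{dist}\bigl(c_n(s)\pm r_n(s)\rho_n(s)v_i,\ \partial K_{\tau_n(r_n(s))}\bigr)\le2\Lambda\delta_n^2 .$$
Consequently, for **every** choice of parameters $s_n$, the sequence
$$\bigl(c_n(s_n),\ r_n(s_n),\ \rho_n(s_n),\ \tau_n(r_n(s_n))\bigr)$$
is collapsing.

**Step 3: all octahedra on a loop face the same way.**
By Proposition 4, $S$ is nonempty and $\sup_s\operatorname{dist}(c_n(s),S)\to0$. The set $S$ is finite and each loop is connected. After passing to a subsequence, we therefore have $c_n(s)\to p$ uniformly in $s$, for a single point $p\in S$.

Put $w=-p$. Since $0\in\operatorname{int}K$, the vector $w$ is interior to $T(K_t,p)$ for every $t$. Write
$$w=\sum_iw_{n,i}(s)\,\rho_n(s)v_i .$$
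For large $n$, none of the continuous functions $w_{n,i}$ has a zero. Otherwise Proposition 4 would give an octahedron $c\pm\rho v_i$ inscribed in some $T(K_t,p)$, with $w$ having a zero coordinate in the basis $(\rho v_i)$. This contradicts Lemma 1.

Since the loop is twisted, $w_{n,i}(s+1)=w_{n,i+1}(s)$. So the three functions $w_{n,0},w_{n,1},w_{n,2}$ have one common sign. After passing to a subsequence, this sign $\epsilon\in\{\pm1\}$ does not depend on $n$.

**Step 4: the contradiction.**
By Lemma 5, choose $s_n$ and $s_n'$ so that $r_n(s_n)=r_n(s_n')$ and $\rho_n(s_n')\rho_n(s_n)^{-1}$ is a half-turn. Because the sizes are equal, the two resulting collapsing sequences have the same parameters $t_n=\tau_n(r_n(s_n))$.

Apply Proposition 4 to both sequences. We obtain two octahedra
$$c\pm\rho v_i,\qquad c'\pm\rho'v_i$$
inscribed in the same cone $C=T(K_t,p)$. The rotation $H=\rho'\rho^{-1}$ is a limit of half-turns, so it is a half-turn.

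Put $e_i=\epsilon\rho v_i$ and $e_i'=\epsilon\rho'v_i=He_i$. Then $\langle e_i,e_j\rangle=\gamma\ge0$ for $i\ne j$. By Step 3, the vector $w\in\operatorname{int}C$ has nonnegative coordinates in both bases. By Lemma 1, these coordinates are nonzero, hence positive. This contradicts Proposition 3.

Theorem B follows, and with it Theorem A. $\blacksquare$
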